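\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\NN{\mathbb N}
\def\F{\mathscr F}
\def\Q{\mathscr Q}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\MN{\RR^{M\times N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Homogenization and lower semicontinuity of three-dimensional objective energies, with non-uniformly bounded coefficients and arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

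\begin{document}
\maketitle

\begin{abstract}
We consider sequences of nonconvex integral functionals of vector-valued functions of $N\leq3$ variables, whose densities depend on the gradient only through the Cauchy--Green tensor. The densities are equi-coercive with an exponent $p>N-1$, and are bounded in $L^1$ on bounded sets of matrices. They are subject to no growth, doubling or uniform Lipschitz condition. We prove that a subsequence $\Gamma$-converges on regular functions to a strongly local integral functional. This gives the Braides--M\"uller homogenization formula on Lipschitz functions for densities of arbitrary growth. It also shows that a finite quasiconvex density of this class is lower semicontinuous along Lipschitz sequences converging weakly in $W^{1,p}$, whatever its growth, and that $W^{1,p}$-quasiconvexity characterizes weak lower semicontinuity in $W^{1,p}$. The last statement is the conjecture of Ball and Murat for this class. The proofs rest on a new way of changing boundary values: at almost every point, either the Cauchy--Green tensor decreases or the new gradient is bounded.
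\end{abstract}

\section{Introduction}
We investigate the limit, as $n\to\infty$, of the vectorial energies
\begin{equation}\label{Fn}
\F_n(v,\om):=\int_\om F_n(x,Dv)\,dx\quad\mbox{for }v:\om\to\RR^M,
\end{equation}
where $\om$ is an open subset of a bounded open set $\Om\subset\RR^N$, and $N=2$ or $N=3$. The densities are \emph{objective}, by which we mean that $F_n(x,\xi)$ is a function of $x$ and $\xi^T\xi$. They are equi-coercive and may be unbounded with respect to $x$. They may also grow arbitrarily fast with respect to $\xi$, at unrelated rates in different directions.

The basic question is whether a $\Gamma$-limit of \eqref{Fn} is again an integral functional. Under a uniform two-sided bound by $|\xi|^p$ the answer is positive (see \cite{Dal}), and in the periodic case the limit density was found by Braides \cite{Bra} and M\"uller \cite{Mul}. Scalar problems with equi-integrable coefficients were treated by Carbone and Sbordone \cite{CaSb}. On the other hand, coefficients which are only bounded in $L^1$ can produce nonlocal limits when $N=3$ and $p=2$ \cite{FeKh,BeBo}. Our starting point is the work of Briane, Casado-D\'iaz, Luna-Laynez and Pallares-Mart\'in \cite{BCLP}. They proved in particular that, for $p>N-1$, an $L^1$ bound on the coefficients ensures locality on $C^1$ functions, even for nonconvex vectorial energies. Their densities satisfy a weighted Lipschitz condition, which forces a growth of the same order $p$ as the coercivity.

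Many stored energies of nonlinear elasticity do not have such a growth, because lengths, areas and volumes enter them with unrelated exponents. A model is
\begin{equation}\label{model}
|\xi|^p+|\cof\xi|^s+\Phi(|\det\xi|),\qquad \xi\in\RR^{3\times3}.
\end{equation}
Beyond $p$-growth, vectorial homogenization is known for convex densities \cite{DuGl,RuSc}, and for nonconvex densities which are comparable to a convex function \cite{AHM,DuGl,APS}. In \cite{AHMZ} the comparison function $G$ is only quasiconvex, but it has to satisfy
\begin{equation}\label{segment}
G(t\xi+(1-t)\zeta)\leq C\big(1+G(\xi)+G(\zeta)\big),\qquad t\in[0,1].
\end{equation}
Such conditions serve to estimate the energy of $\ph u+(1-\ph)v$ for a cut-off function $\ph$. They fail for \eqref{model} as soon as $2s>p$.

The same difficulty is already present for a single density $W(\xi)$. Quasiconvexity implies weak lower semicontinuity in $W^{1,p}$ if $W$ has growth $p$ \cite{Mor,AcFu}. Following Marcellini \cite{Mar}, Fonseca and Mal\'y \cite{FoMa} proved lower semicontinuity along regular sequences when the growth exponent is less than $pN/(N-1)$; see also \cite{Kri}. For polyconvex densities and $p>N-1$, Dacorogna and Marcellini \cite{DaMa} need no upper bound, thanks to the weak continuity of minors. For general sequences in $W^{1,p}$, Ball and Murat \cite{BaMu} proved that $W^{1,p}$-quasiconvexity is necessary and conjectured that it is sufficient. Mandallena \cite{Man} obtained sufficiency under an additional localization hypothesis.

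Here we show that, in dimension at most three and for $p>N-1$, objectivity replaces all these upper bounds. Theorem~\ref{thm1} is a compactness and integral representation result with $L^1$-bounded coefficients. As in \cite{BCLP}, the representation is obtained on regular functions; in addition, a lower bound holds on all of $W^{1,p}$. Theorem~\ref{thm2} gives the periodic homogenization formula. Theorem~\ref{thm3} removes the restriction of \cite{FoMa} on the growth, and proves the Ball--Murat conjecture, for finite continuous objective densities. The main case is $N=3$. The planar case is simpler and is covered by the same proof.

The proof avoids convex combinations with large gradients. An objective rank-one convex density is a nondecreasing function of $\xi^T\xi$, a property familiar from \cite{Pip,LDR}. Hence composition with a $1$-Lipschitz map of $\RR^M$ never increases the energy. As in \cite{BCLP,FoMa}, the condition $p>N-1$ provides hypersurfaces on which a given sequence $u_n$ behaves well. On such a plane $u_n$ is $K$-Lipschitz outside a set of area $O(K^{-p})$. The image of this exceptional set, and of a thin tent built over it, has a projection of area $O(K^{2-p})$, which is small. We collapse this projection by a $1$-Lipschitz map close to the identity, so that it becomes locally a tree. In a tree one can truncate, exactly as for scalar functions. This joins $u_n$ to a Lipschitz function across a layer of vanishing thickness, and at each point the new gradient is either bounded or dominated by $Du_n$ (Lemma~\ref{face}).

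Several ingredients are borrowed. Lipschitz maps which collapse planar sets of small area go back to Preiss and Matou\v sek (see \cite{ACP}). G\'asp\'ar \cite{Gas} recently constructed, in any dimension, proximal maps close to the identity which collapse a compact set of small measure. The map $T$ of Lemma~\ref{collapse} is a variant of these for open sets, which we obtain from optimal transport. The link between maps of rank one and trees appears in \cite{WeYo}. We also use the oscillation estimate for weakly monotone functions \cite{Manf}, Lipschitz truncation \cite{AcFu}, the description of a functional by its minima \cite{DMMo}, and the blow-up method \cite{FoMu}.

\subsection*{Notations}
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm of a vector, the \emph{operator} norm of a matrix, and the Lebesgue measure of a set. We write $t^+:=\max(t,0)$.
\item For $\xi,\zeta\in\MN$, $\zeta\preceq\xi$ means $\zeta^T\zeta\leq\xi^T\xi$, that is, $|\zeta e|\leq|\xi e|$ for all $e\in\RR^N$. This relation is transitive and implies $|\zeta|\leq|\xi|$. The set $\{\zeta:\zeta\preceq\xi\}$ is closed and convex. If $v$ is a Sobolev function and $T$ is $1$-Lipschitz, then $D(T\circ v)\preceq Dv$ a.e.
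\item Cubes are open, with sides parallel to the axes, and $Y:=(0,1)^N$.
\item $W^{1,\infty}_0:=W^{1,\infty}\cap W^{1,1}_0$, and $C^1(\overline\om)$ consists of restrictions of functions of $C^1(\RR^N)$.
\item $\mu^L$ is the density of the absolutely continuous part of a measure $\mu$.
\item The value of the constant $C$ may change at each occurrence.
\end{itemize}
With general growth the limit may depend on the class of competitors. We take them in $W^{1,q}$ for a fixed $q\in[p,\infty]$. The most important choices are $q=p$ and $q=\infty$.

\begin{definition}
The sequence $\F_n(\cdot,\om)$ $\Gamma$-converges at $u$ to a number $\F(u,\om)$ if
\[
\F(u,\om)\leq\liminf_{n\to\infty}\F_n(u_n,\om)
\]
for all $u_n\in W^{1,q}(\om)^M$ converging to $u$ in $L^1(\om)^M$, and if $\F_n(u_n,\om)\to\F(u,\om)$ for one such sequence, called a recovery sequence.
\end{definition}

\section{Statement of the results and examples}
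\subsection{The main results}
Throughout the paper,
\[
N\in\{2,3\},\qquad M\geq1,\qquad N-1<p<\infty,\qquad p\leq q\leq\infty,
\]
and $\Om\subset\RR^N$ is bounded and open. Let $F_n:\Om\times\MN\to[0,\infty)$ be Carath\'eodory functions which satisfy the following conditions for a.e. $x$ and all $\xi$.
\begin{itemize}
\item For some constants $\alpha>0$ and $\beta\geq0$,
\begin{equation}\label{coer}
F_n(x,\xi)\geq\alpha|\xi|^p-\beta.
\end{equation}
\item For every orthogonal matrix $P\in O(M)$,
\begin{equation}\label{obj}
F_n(x,P\xi)=F_n(x,\xi).
\end{equation}
\item For each $k\in\NN$ there is a sequence $\{a_{n,k}\}_n$, bounded in $L^1(\Om)$, such that
\begin{equation}\label{bound}
F_n(x,\xi)\leq a_{n,k}(x)\quad\mbox{if }|\xi|\leq k.
\end{equation}
The dependence of the $L^1$ bound on $k$ is arbitrary.
\item Finally,
\begin{equation}\label{alt}
\mbox{either }q=\infty,\quad\mbox{or each }F_n(x,\cdot)\mbox{ is rank-one convex.}
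\end{equation}
\end{itemize}
After a diagonal extraction we may assume that there are finite nonnegative measures $\mu_k,\mu$ on $\Om$ and constants $C_k$ such that
\begin{equation}\label{mu}
a_{n,k}\stackrel*\rightharpoonup\mu_k\ \mbox{ as }n\to\infty,\qquad\mu_k\leq C_k\,\mu,\qquad\forall\,k\in\NN.
\end{equation}
For instance, $\mu=\sum_k2^{-k}\mu_k/(1+\mu_k(\Om))$ is suitable. We fix any such $\mu$. An open set $\om$ is called \emph{admissible} if $\om\subset\subset\Om$ and $\mu(\partial\om)=0$. For a cube $Q\subset\subset\Om$ we set
\begin{equation}\label{mn}
m_n(\xi,Q):=\inf\big\{\F_n(v,Q):\ v\in\xi x+W^{1,q}_0(Q)^M\big\}.
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{coer} to \eqref{mu}. There exist a subsequence and a Borel function $F:\Om\times\MN\to[0,\infty)$ with the following properties. On each bounded set of matrices, $F(x,\cdot)$ is bounded and Lipschitz, uniformly in $x$. Moreover:
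\begin{itemize}
\item[(i)] If $\om$ is admissible and $u\in C^1(\overline\om)^M$, then $\F_n(\cdot,\om)$ $\Gamma$-converges at $u$ to
\[
\int_\om F(x,Du)\,d\mu.
\]
There is a recovery sequence in $u+W^{1,q}_0(\om)^M$ which converges uniformly. If $\mu$ is absolutely continuous, the same holds for every Lipschitz function $u$.
\item[(ii)] If $\om\subset\Om$ is open, $u\in W^{1,p}(\om)^M$, and $u_n\in W^{1,q}(\om)^M$ converges to $u$ in $L^1(\om)^M$, then
\[
\int_\om F(x,Du)\,\mu^L\,dx\leq\liminf_{n\to\infty}\F_n(u_n,\om).
\]
\item[(iii)] Suppose that $\mu$ is the Lebesgue measure and that $m_n(\xi,Q)\to W_0(\xi)|Q|$ for all $\xi$ and all cubes $Q\subset\subset\Om$. Then no extraction is needed, and one can take $F(x,\xi)=W_0(\xi)$.
\end{itemize}
\end{theorem}

The first consequence concerns periodic media.

\begin{theorem}\label{thm2}
Let $W:\RR^N\times\MN\to[0,\infty)$ be a Carath\'eodory function, $Y$-periodic in the first variable, which satisfies \eqref{coer}, \eqref{obj}, \eqref{alt}, and $\sup_{|\xi|\leq k}W(\cdot,\xi)\in L^1(Y)$ for all $k$. Define
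\[
W_{\rm hom}(\xi):=\inf_{j\geq1}\ \inf\Big\{\frac1{j^N}\int_{jY}W(y,\xi+D\ph)\,dy:\ \ph\in W^{1,q}_0(jY)^M\Big\}.
\]
Let $\om$ be a bounded open set with $|\partial\om|=0$, and let $\ep_n\to0^+$. Then the functionals $\int_\om W(x/\ep_n,Dv)\,dx$ $\Gamma$-converge at every Lipschitz function $u$ to $\int_\om W_{\rm hom}(Du)\,dx$, with a recovery sequence in $u+W^{1,q}_0(\om)^M$. The liminf inequality holds at every $u\in W^{1,p}(\om)^M$.
\end{theorem}

The second one concerns a single density.

\begin{theorem}\label{thm3}
Let $W:\MN\to[0,\infty)$ be continuous, with $W(P\xi)=W(\xi)$ for all $P\in O(M)$. The following assertions are equivalent.
\begin{itemize}
\item[(a)] $W$ is $W^{1,q}$-quasiconvex, that is, $W(\xi)\leq\int_YW(\xi+D\ph)\,dy$ for all $\xi$ and all $\ph\in W^{1,q}_0(Y)^M$.
\item[(b)] Whenever $u_n\in W^{1,q}(\Om)^M$ converges weakly in $W^{1,p}(\Om)^M$ to some $u\in W^{1,p}(\Om)^M$,
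\[
\int_\Om W(Du)\,dx\leq\liminf_{n\to\infty}\int_\Om W(Du_n)\,dx.
\]
\end{itemize}
\end{theorem}

For $q=\infty$, condition (a) is Morrey's quasiconvexity. For $q=p$, the equivalence is the Ball--Murat conjecture for these densities.

\begin{remark}
If $M>N$, condition \eqref{obj} is just frame indifference. If $M=N$, it also requires that the density be given by the same function of $\xi^T\xi$ for both signs of $\det\xi$. This is the case for the hyperelastic examples of \cite{BCLP}, once they are written in terms of the deformation gradient. As in that paper, the densities are finite, so the constraint $\det Du>0$ is not covered. We make no claim for $N\geq4$, nor about equality in Theorem~\ref{thm1}~(ii) at non-Lipschitz functions. Theorem~\ref{thm1} does not contain the results of \cite{BCLP}, which hold in all dimensions and without objectivity.
\end{remark}

\subsection{Auxiliary lemmas}
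Objectivity is used only through the monotonicity property
\begin{equation}\label{mono}
\zeta\preceq\xi\ \Longrightarrow\ F_n(x,\zeta)\leq F_n(x,\xi).
\end{equation}

\begin{lemma}\label{reduc}
If $F_n(x,\cdot)$ is rank-one convex and satisfies \eqref{obj}, then it satisfies \eqref{mono}. Moreover, it is enough to prove Theorem~\ref{thm1} for densities satisfying \eqref{mono}.
\end{lemma}

The next lemma changes the boundary values on a cube. Set $\kappa:=4(4^{2N}+2)$. For a cube $Q$ of side $h$, define the frame
\[
Q^\eta:=\{x\in\overline Q:\ \dist(x,\partial Q)\leq\kappa\eta h\}.
\]

\begin{lemma}\label{cube}
Assume \eqref{coer}, \eqref{bound}, \eqref{mu} and \eqref{mono}. Let $Q\subset\subset\Om$ be a cube of side $h$, let $R\in\NN$ and $0<\eta<1/(2\kappa)$. Let $u,v$ be $R$-Lipschitz on $Q$, with $|u-A|\leq\eta h$ and $|v-A|\leq\eta h$ for some affine function $A$. Let $u_n\in W^{1,q}(Q)^M$ converge to $u$ in $L^1(Q)^M$, with $\F_n(u_n,Q)$ bounded. Then, along a subsequence, there exist $v_n\in v+W^{1,q}_0(Q)^M$ such that $|v_n-v|\leq h$ and
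\[
\limsup_{n\to\infty}\big(\F_n(v_n,Q)-\F_n(u_n,Q)\big)\leq\mu_{R+1}(Q^\eta).
\]
\end{lemma}

It has the following consequence, which plays the role of the fundamental estimate.

\begin{corollary}\label{fund}
Assume \eqref{coer}, \eqref{bound}, \eqref{mu} and \eqref{mono}. Let $\om$ be admissible, and let $u,v\in C^1(\overline\om)^M$ satisfy $|Du|,|Dv|\leq R\in\NN$. Let $u_n\in W^{1,q}(\om)^M$ converge to $u$ in $L^1(\om)^M$, with $\F_n(u_n,\om)$ bounded. Then there exist $v_n\in v+W^{1,q}_0(\om)^M$, converging uniformly to $v$, such that
\[
\limsup_{n\to\infty}\big(\F_n(v_n,\om)-\F_n(u_n,\om)\big)\leq2N^2\kappa\,\|Du-Dv\|_{L^\infty(\om)}\,\mu_{R+1}(\om).
\]
\end{corollary}

Lemma~\ref{cube} is obtained by applying the following result to each face of the cube. It is the core of the paper, and it involves no energy.

\begin{lemma}\label{face}
Let $Q'\subset\subset Q$ be cubes, let $\eta>0$, and let $e\in\{\pm e_1,\dots,\pm e_N\}$. Let $v_n\rightharpoonup v$ in $W^{1,p}(Q)^M$, where $v$ is $R$-Lipschitz and $|v-A|\leq\eta$ for some affine function $A$. Then the following holds for a.e. $t$ such that the hyperplane $\{x\cdot e=t\}$ meets $Q'$. There exist a subsequence, a constant $L$, positive numbers $\delta_n\to0$, and functions $w_n\in W^{1,p}(Q')^M$ such that, a.e. in $Q'$,
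\begin{equation}\label{three}
\left\{\begin{array}{ll}
Dw_n\preceq Dv_n, & \mbox{if }x\cdot e<t,\\[1mm]
Dw_n\preceq Dv_n\ \mbox{ or }\ |Dw_n|\leq L, & \mbox{if }t<x\cdot e<t+\delta_n,\\[1mm]
|Dw_n|\leq R, & \mbox{if }x\cdot e>t+\delta_n.
\end{array}\right.
\end{equation}
Moreover, $w_n$ converges uniformly to an $R$-Lipschitz function $w$ with $|w-A|\leq4\eta$.
\end{lemma}

Its proof uses two further lemmas. The first one is a vectorial substitute for the maximum principle.

\begin{lemma}\label{regul}
Let $Q'\subset\subset Q$ be cubes, and let $v_n\rightharpoonup v$ in $W^{1,p}(Q)^M$ with $v$ Lipschitz. There exist $\tilde v_n\in W^{1,p}(Q')^M$, defined at every point of $\overline{Q'}$, and lower semicontinuous functions $H_n:Q\to[0,\infty]$, bounded in $L^p(Q)$, such that $\tilde v_n\to v$ uniformly on $\overline{Q'}$, $D\tilde v_n\preceq Dv_n$ a.e. in $Q'$, and
\begin{equation}\label{onept}
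|\tilde v_n(y)-\tilde v_n(x)|\leq H_n(x)\,|y-x|\quad\mbox{for all }x\neq y\mbox{ in }\overline{Q'}.
\end{equation}
\end{lemma}

The second one provides a two-dimensional analogue of the truncation of a real number $b$ at distance $s$ from $a$.

\begin{lemma}\label{collapse}
Let $d\in\{1,2\}$, and let $U\subset\RR^d$ be bounded and open. There is a $1$-Lipschitz map $T:\RR^d\to\RR^d$ with
\[
T={\rm id}\ \mbox{ if }d=1,\qquad|T-{\rm id}|\leq2|U|^{1/2}\ \mbox{ if }d=2,
\]
and there are functions $\ell(a,b)\in[0,|a-b|]$ and $\gamma(a,b,s)\in\RR^d$, defined for $s\geq0$ whenever the segment $[a,b]$ lies in $U$, with the following properties. If $a,a',b,b'$ belong to a ball contained in $U$, then
\begin{itemize}
\item[(i)] $\gamma(a,b,0)=T(a)$, and $\gamma(a,b,s)=T(b)$ for $s\geq\ell(a,b)$;
\item[(ii)] $|\ell(a,b)-\ell(a',b')|\leq|a-a'|+|b-b'|$, and
\[
|\gamma(a,b,s)-\gamma(a',b',s')|\leq2|a-a'|+|b-b'|+|s-s'|;
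\]
\item[(iii)] $\gamma(a,b',s)=\gamma(a,b,s)$ if $s+|b-b'|\leq\ell(a,b)$.
\end{itemize}
\end{lemma}

\subsection{Examples}
In the first two examples $M=N=3$, and $\xi$ stands for the deformation gradient.

\subsubsection*{Example 1}
Let $p>2$, $s\geq1$, and let $\Phi:[0,\infty)\to[0,\infty)$ be any continuous function. Consider the densities of Ogden type
\[
F_n(x,\xi):=b_n(x)|\xi|^p+c_n(x)|\cof\xi|^s+d_n(x)\,\Phi(|\det\xi|),
\]
where $b_n\geq\alpha>0$ and $c_n,d_n\geq0$ are bounded in $L^1(\Om)$. Conditions \eqref{coer} and \eqref{bound} are clear, and \eqref{obj} follows from $\cof(P\xi)=\pm P\cof\xi$. Hence Theorem~\ref{thm1} applies with $q=\infty$. If $\Phi$ is convex and nondecreasing, then $F_n(x,\cdot)$ is polyconvex and every $q\in[p,\infty]$ is allowed.

For constant positive coefficients, the density is of order $t^p$ at $\diag(2t,0,0)$ and at $\diag(0,2t,0)$, and at least of order $t^{2s}$ at their midpoint. So, if $2s>p$, it has neither $p$-growth nor convex growth, and it violates \eqref{segment}.

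\subsubsection*{Example 2}
Set $E:=\frac12(\xi^T\xi-I)$. An anisotropic Saint Venant--Kirchhoff matrix reinforced by exponentially stiffening fibers is described by
\[
F_n(x,\xi):=A_n(x)E:E+d_n(x)\Big[\exp\big((|\xi\nu_n(x)|^2-1)^2\big)-1\Big].
\]
Assume that the tensors $A_n$ are uniformly positive definite on symmetric matrices, that $|A_n|$ and $d_n\geq0$ are bounded in $L^1(\Om)$, and that $\nu_n$ is a measurable field of unit vectors. Since $|E|\geq\frac12(|\xi|^2-1)$, Theorem~\ref{thm1} applies with $p=4$ and $q=\infty$, for any arrangement of the fibers.

\subsubsection*{Example 3}
The condition $p>N-1$ cannot be weakened in Theorem~\ref{thm1} when $N=3$. Indeed, the scalar densities $a_n(x)|\xi|^2$ of \cite{FeKh,BeBo} satisfy \eqref{coer} to \eqref{alt} with $p=2$, and their limit is nonlocal. Theorem~\ref{thm3} fails for $M=N=3$, $p<2$, $q=\infty$ and $W=|\det|$, by the example of Mal\'y \cite{Mal}. We leave open the case $p=2$, $N=3$ of that theorem.

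\section{Proof of the results}
\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{reduc} we may assume \eqref{mono}. We proceed in five steps.

\medskip\noindent\emph{First step: Linear functions.}
Translate the dyadic grid so that all its hyperplanes are $\mu$-negligible. Let $\Q_j$ be the family of its cubes of side $2^{-j}$ which are relatively compact in $\Om$, and let $\Q:=\bigcup_j\Q_j$. Let $\mathscr D$ be any countable dense subset of $\MN$. We extract a subsequence such that
\[
m(\xi,Q):=\lim_{n\to\infty}m_n(\xi,Q)\quad\mbox{exists for all }\xi\in\mathscr D,\ Q\in\Q.
\]
This is the subsequence of the statement. For $|\xi|\leq k$ we have $0\leq m(\xi,Q)\leq\mu_k(Q)$. By patching competitors, $m(\xi,\cdot)$ is subadditive under dyadic subdivision. Hence
\begin{equation}\label{lambda}
\lambda(\xi,Q):=\lim_{j\to\infty}\ \sum_{Q'\in\Q_j,\ Q'\subset Q}m(\xi,Q')
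\end{equation}
is a nondecreasing limit. It is additive under dyadic subdivision, and $m(\xi,Q)\leq\lambda(\xi,Q)\leq\mu_k(Q)$.

We claim that $\F_n(\cdot,Q)$ $\Gamma$-converges at $\xi x$ to $\lambda(\xi,Q)$. Let $u_n\to\xi x$ in $L^1(Q)^M$. To prove the lower bound we may pass to a subsequence with bounded energy. Corollary~\ref{fund} with $u=v=\xi x$ gives $\liminf_n\F_n(u_n,Q')\geq m(\xi,Q')$ for each dyadic cube $Q'\subset Q$. Summing over $Q'\in\Q_j$ and letting $j\to\infty$, we get the lower bound.

For the upper bound, take almost minimizers for $m_n(\xi,Q')$ and compose them with the nearest point projection onto the convex set $\xi\overline{Q'}$. This preserves the boundary values and, by \eqref{mono}, does not increase the energy. Patching these functions over the cubes $Q'\in\Q_j$ contained in $Q$, we obtain a sequence within distance $\sqrt N\,2^{-j}|\xi|$ of $\xi x$, whose energies converge to the sum in \eqref{lambda}. A diagonal argument proves the claim.

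\medskip\noindent\emph{Second step: Construction of $F$.}
Let $\xi,\zeta\in\mathscr D$ have norm at most $k$. Apply Corollary~\ref{fund} to a recovery sequence for $u=\xi x$, with $v=\zeta x$, and then exchange $\xi$ and $\zeta$. This gives
\begin{equation}\label{lip}
|\lambda(\xi,Q)-\lambda(\zeta,Q)|\leq2N^2\kappa\,C_{k+1}\,|\xi-\zeta|\,\mu(Q).
\end{equation}
Let $Q_j(x)$ be the dyadic cube of side $2^{-j}$ which contains $x$. On each cube of $\Q$, the quotients $\lambda(\xi,Q_j(x))/\mu(Q_j(x))$ form a bounded martingale with respect to $\mu$. Thus, outside a $\mu$-negligible Borel set, they converge for every $\xi\in\mathscr D$ to a limit $F(x,\xi)$, and
\begin{equation}\label{repr}
\lambda(\xi,Q)=\int_QF(x,\xi)\,d\mu\quad\mbox{for }\xi\in\mathscr D,\ Q\in\Q.
\end{equation}
We set $F=0$ on the exceptional set. By \eqref{lip}, $F(x,\cdot)$ extends to $\MN$ with the stated bounds.

Under the assumption of (iii) no extraction is made, and $\lambda(\xi,Q)=W_0(\xi)|Q|$. Since $\mathscr D$ may contain any two prescribed matrices, \eqref{lip} shows that $W_0$ is continuous. So $F(x,\cdot)=W_0$ for a.e. $x$, which proves (iii).

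\medskip\noindent\emph{Third step: Functions of class $C^1$.}
Let $\om$ be admissible, $u\in C^1(\overline\om)^M$ and $\ep\in(0,1)$. Choose finitely many disjoint cubes $Q_i\in\Q$ contained in $\om$, and matrices $\xi_i\in\mathscr D$, such that
\[
\mu\Big(\overline\om\setminus\bigcup_iQ_i\Big)\leq\ep,\qquad|Du-\xi_i|\leq\ep\ \mbox{ in }Q_i.
\]
By \eqref{repr}, $\sum_i\lambda(\xi_i,Q_i)$ differs from $\int_\om F(x,Du)\,d\mu$ by at most $C\ep$, with $C$ independent of $\ep$.

Let $u_n\to u$ with bounded energy. Corollary~\ref{fund} in $Q_i$ with $v=\xi_ix$, together with the first step, yields
\[
\liminf_{n\to\infty}\F_n(u_n,Q_i)\geq\lambda(\xi_i,Q_i)-C\ep\,\mu(Q_i).
\]
Summing over $i$ and letting $\ep\to0$ gives the lower bound. Conversely, apply Corollary~\ref{fund} to a recovery sequence for $\xi_ix$. We get functions in $u+W^{1,q}_0(Q_i)^M$ which converge uniformly to $u$, and whose energies have upper limit at most $\lambda(\xi_i,Q_i)+C\ep\mu(Q_i)$. Extend them by $u$ outside the cubes. By \eqref{bound} and \eqref{mu} this costs at most $C\ep$ in the limit. A diagonal argument gives the recovery sequence.

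\medskip\noindent\emph{Fourth step: Proof of (ii).}
We may assume that the energies converge to a finite limit, and that $F_n(\cdot,Du_n)\stackrel*\rightharpoonup\nu$ as measures on $\om$. It is enough to show that
\begin{equation}\label{blow}
F(x_0,Du(x_0))\,\mu^L(x_0)\leq\nu^L(x_0)\quad\mbox{for a.e. }x_0\in\om.
\end{equation}
For $\xi\in\mathscr D$, the functions $x\mapsto(\lambda-m)(\xi,Q_j(x))/|Q_j(x)|$ are nonnegative. By \eqref{lambda}, their Lebesgue integral over any cube of $\Q$ tends to zero. Fatou's lemma and \eqref{repr} then give, for a.e. $x_0$,
\begin{equation}\label{dens}
\limsup_{j\to\infty}\frac{m(\xi,Q_j(x_0))}{|Q_j(x_0)|}=F(x_0,\xi)\,\mu^L(x_0),\qquad\forall\,\xi\in\mathscr D.
\end{equation}
We may also assume that $u$ is differentiable at $x_0$ in the $L^1$ sense, and that the measures $|\mu-\mu^L(x_0)\,dx|$ and $|\nu-\nu^L(x_0)\,dx|$ have density zero at $x_0$.

Put $\xi_0:=Du(x_0)$. Fix an integer $R>|\xi_0|$, a number $\eta\in(0,1/(2\kappa))$, and $\xi\in\mathscr D$ with $|\xi|\leq R$ and $N|\xi-\xi_0|\leq\eta$. Restrict $j$ to a sequence which realizes the upper limit in \eqref{dens}, and write $Q_j(x_0)=x_j+h_jY$. Define
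\[
\hat F_j(y,\zeta):=F_{n_j}(x_j+h_jy,\zeta),\qquad
\hat u_j(y):=\frac{u_{n_j}(x_j+h_jy)-u(x_0)-\xi_0(x_j-x_0)}{h_j}.
\]
Letting first $n\to\infty$ and then $j\to\infty$, we can choose $n_j$ by a diagonal argument so that:
\begin{itemize}
\item $\hat u_j\to\xi_0y$ in $L^1(Y)^M$, and $\limsup_j\int_Y\hat F_j(y,D\hat u_j)\,dy\leq\nu^L(x_0)$;
\item $h_j^{-N}m_{n_j}(\xi,Q_j(x_0))\to F(x_0,\xi)\,\mu^L(x_0)$;
\item for every $k$, the functions $a_{n_j,k}(x_j+h_j\,\cdot)$ are bounded in $L^1((-1,2)^N)$, and their weak-$*$ cluster points are at most $C_k\,\mu^L(x_0)\,dy$.
\end{itemize}
After a further extraction, Lemma~\ref{cube} applies to the densities $\hat F_j$ on $(-1,2)^N$, with $Q=Y$, $u=A=\xi_0y$ and $v=\xi y$. The functions it provides are, after scaling back, competitors for $m_{n_j}(\xi,Q_j(x_0))$. Therefore
\[
F(x_0,\xi)\,\mu^L(x_0)\leq\nu^L(x_0)+2N\kappa\eta\,C_{R+1}\,\mu^L(x_0).
\]
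Letting $\eta\to0$, so that $\xi\to\xi_0$, we obtain \eqref{blow}.

\medskip\noindent\emph{Fifth step: Lipschitz functions.}
Let $\mu$ be absolutely continuous, let $\om$ be admissible, and let $u$ be $R$-Lipschitz. The lower bound is (ii). Given $\ep>0$, choose an admissible set $\om'\subset\subset\om$ with $\mu(\om\setminus\om')\leq\ep$. By mollification and cut-off there is $\tilde u\in u+W^{1,\infty}_0(\om)^M$, smooth near $\overline{\om'}$, such that
\[
|D\tilde u|\leq R+1,\qquad|\tilde u-u|\leq\ep,\qquad\int_{\om'}|D\tilde u-Du|\,d\mu\leq\ep.
\]
Take the recovery sequence of the third step for $\tilde u$ in $\om'$, and extend it by $\tilde u$. The upper limit of its energies is at most $\int_\om F(x,Du)\,d\mu+C\ep$. A diagonal argument completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Take $\Om\supset\supset\om$ and $F_n(x,\xi):=W(x/\ep_n,\xi)$. The functions $\sup_{|\xi|\leq k}F_n(\cdot,\xi)$ converge weakly to constants, so \eqref{mu} holds with the Lebesgue measure as $\mu$. By Theorem~\ref{thm1} it suffices to check that $m_n(\xi,Q)\to W_{\rm hom}(\xi)|Q|$ for every cube $Q$.

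For the upper bound, fill $\ep_n^{-1}Q$ with disjoint integer translates of $jY$, and use the same competitor in each of them. For the lower bound, extend any competitor on $\ep_n^{-1}Q$ by $\xi y$ to a smallest cube with integer vertices containing it. In both cases the remaining region is covered by $O(\ep_n^{1-N})$ unit cells. On each of them the energy of $\xi y$ is $\int_YW(y,\xi)\,dy$, so this region does not contribute after multiplication by $\ep_n^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Assume (a). Then $W$ is finite and quasiconvex, hence rank-one convex. For $\ep>0$, the constant sequence $F_n(x,\xi):=W(\xi)+\ep|\xi|^p$ satisfies \eqref{coer} to \eqref{mu} with the Lebesgue measure. By (a) and Jensen's inequality, $m_n(\xi,Q)=(W(\xi)+\ep|\xi|^p)|Q|$. A sequence as in (b) converges in $L^1(\Om)^M$, so Theorem~\ref{thm1} (ii) and (iii) give
\[
\int_\Om W(Du)\,dx\leq\liminf_{n\to\infty}\int_\Om W(Du_n)\,dx+\ep\sup_n\int_\Om|Du_n|^p\,dx.
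\]
Letting $\ep\to0$ we get (b).

Conversely, assume (b) and extend $\ph\in W^{1,q}_0(Y)^M$ periodically. Take a cube $x_0+hY\subset\Om$. Set $u_n:=\xi x+\frac hn\ph(n(x-x_0)/h)$ in this cube and $u_n:=\xi x$ elsewhere. Then $u_n\rightharpoonup\xi x$ in $W^{1,p}(\Om)^M$, and (b) reduces to the inequality in (a).
\end{proof}

\subsection{Proof of the lemmas}
\begin{proof}[Proof of Lemma~\ref{collapse}]
If $d=1$, take $\ell(a,b):=|a-b|$, and let $\gamma(a,b,s)$ be the point of $[a-s,a+s]$ nearest to $b$. From now on $d=2$ and $U\neq\emptyset$.

\medskip\noindent\emph{First step: Construction of $T$.}
Define $r$ by $\pi r^2=|U|$. By Brenier's theorem \cite{Bre}, there is a convex function $\psi$ whose gradient transports the Lebesgue measure on $U$ onto the Lebesgue measure on $B(0,r)$. By \cite[Theorem~4.4 and Remark~4.5]{McC}, its Alexandrov Hessian has determinant $1$ a.e. in $U$. The distributional Hessian of a convex function is a nonnegative matrix-valued measure, whose absolutely continuous part is the Alexandrov Hessian. Hence $\Delta\psi\geq2$ in $U$ in the sense of distributions.

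Replace $\psi$ by the supremum of its tangent planes at the points of $U$ where $|\nabla\psi|\leq r$. This does not change $\psi$ in $U$, and now
\[
\psi(y)=\sup_i\,(z_i\cdot y+c_i)\ \mbox{ on }\RR^2,\qquad|z_i|\leq r.
\]
The function $f(y):=\frac12|y|^2-2\psi(y)$ is continuous and superlinear, and $\Delta f\leq-2$ in $U$. For $z\in\RR^2$, let $Z(z)$ be the nonempty compact set of minimum points of $y\mapsto f(y)-z\cdot y$. A strictly superharmonic function has no local minimum, so $Z(z)\cap U=\emptyset$.

The Legendre transform of $f$ is
\[
f^*(z)=\sup_i\big(\tfrac12|z+2z_i|^2+2c_i\big)=\tfrac12|z|^2+g(z),
\]
where $g$ is finite, convex and $2r$-Lipschitz. Let $T(y)$ be the minimum point of $z\mapsto\frac12|z-y|^2+g(z)$. This proximal map is $1$-Lipschitz, and $T(y)=z$ if and only if $y\in z+\partial g(z)=\partial f^*(z)$. In particular, $|T-{\rm id}|\leq2r$. The formula for the subdifferential of a maximum of affine functions gives $\partial f^*(z)={\rm conv}\,Z(z)$. Thus
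\begin{equation}\label{fiber}
T^{-1}(z)={\rm conv}\,Z(z),\qquad Z(z)\cap U=\emptyset.
\end{equation}

\medskip\noindent\emph{Second step: Images of triangles.}
We claim that if the closed triangle $\Sigma$ with vertices $a,b,c$ lies in $U$, then
\begin{equation}\label{tripod}
T([a,c])\subset T([a,b])\cup T([b,c]).
\end{equation}
This is clear if the vertices are collinear. Otherwise, let $y\in[a,c]$ and $z:=T(y)$. Let $H$ be the closed half-plane which contains $b$ and whose boundary contains $[a,c]$. Since $y\in{\rm conv}\,Z(z)$, some point $y'\in Z(z)$ lies in $H$. By \eqref{fiber}, $y'\notin\Sigma$. The segment $[y,y']$ stays in $H$ and leaves $\Sigma$, so it meets $[a,b]\cup[b,c]$. As $T=z$ on this segment, \eqref{tripod} follows.

\medskip\noindent\emph{Third step: Construction of $\ell$ and $\gamma$.}
Let $\ell(a,b)=\ell(b,a)\leq|a-b|$ be the length of the curve $t\in[0,1]\mapsto T(a+t(b-a))$. Let $\gamma(a,b,\cdot)$ be its arclength parametrization, extended by $T(b)$ for $s\geq\ell(a,b)$. Property (i) holds, and $\gamma$ is $1$-Lipschitz in $s$. Since the fibers of $T$ are convex, the curve takes each of its values on an interval of $t$. So $\gamma(a,b,\cdot)$ is injective on $[0,\ell(a,b)]$.

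Let $a,b,b'$ lie in a ball contained in $U$, and consider the arcs $J:=T([a,b])$ and $J':=T([a,b'])$. Let $z\in J\cap J'$, say $z=T(y)=T(y')$ with $y\in[a,b]$ and $y'\in[a,b']$. Then $T=z$ on $[y,y']$, and \eqref{tripod} gives $T([a,y])=T([a,y'])$. Hence the two arcs, and their arclength parametrizations, coincide from $T(a)$ up to $z$. By compactness there is $\sigma\leq\min(\ell(a,b),\ell(a,b'))$ such that
\[
\gamma(a,b,\cdot)=\gamma(a,b',\cdot)\ \mbox{ on }[0,\sigma],\qquad J\cap J'=\gamma(a,b,[0,\sigma]).
\]
By \eqref{tripod} again, the disjoint sets $J\setminus J'$ and $J'\setminus J$ are contained in $T([b,b'])$. Comparing their lengths, we get
\[
\big(\ell(a,b)-\sigma\big)+\big(\ell(a,b')-\sigma\big)\leq|b-b'|.
\]
This proves (iii), and shows that $\ell$ and $\gamma$ are $1$-Lipschitz in $b$. The estimates with respect to $a$ follow from the symmetry of $\ell$ and from $\gamma(a,b,s)=\gamma\big(b,a,(\ell(a,b)-s)^+\big)$.
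\end{proof}

\begin{proof}[Proof of Lemma~\ref{regul}]
Let $R$ be the Lipschitz constant of $v$, and fix a cube $Q''$ with $Q'\subset\subset Q''\subset\subset Q$.

\medskip\noindent\emph{First step: Uniform convergence.}
Fix a small $h>0$. Consider a direction $i$, and an interval $(jh,(j+1)h)$ contained in the $i$-th projection of $Q$. By Fubini's theorem we can choose $t$ in this interval, depending on $n$, such that the trace of $v_n$ on $S:=Q\cap\{x_i=t\}$ satisfies
\[
\|v_n\|^p_{W^{1,p}(S)}\leq\frac Ch,\qquad\|v_n-v\|^p_{L^p(S)}\leq\frac Ch\,\|v_n-v\|^p_{L^p(Q)}.
\]
Since $p>N-1$, the space $W^{1,p}(S)$ is compactly embedded in $C^0(\overline S)$. Hence, for fixed $h$, the supremum of $|v_n-v|$ on all these sections tends to zero. This remains true with $h=h_n$, if $h_n\to0$ slowly enough.

The sections cut a neighborhood of $\overline{Q''}$ into boxes of diameter at most $2\sqrt Nh_n$. There are numbers $\ep_n\to0$ such that, for each box, the values of $v$ in the box and the values of $v_n$ on its boundary lie in a common closed ball of radius $\ep_n$. In the box, compose $v_n$ with the projection onto that ball. The traces are unchanged. We obtain an element of
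\[
\mathscr A_n:=\big\{w\in W^{1,p}(Q'')^M:\ Dw\preceq Dv_n\ \mbox{ and }\ |w^i-v^i|\leq2\ep_n\ \mbox{ a.e., }\ i=1,\dots,M\big\}.
\]
For the finitely many initial indices we take $\ep_n$ so large that $0\in\mathscr A_n$.

\medskip\noindent\emph{Second step: The oscillation estimate.}
The set $\mathscr A_n$ is nonempty, bounded, closed and convex. Let $w$ minimize $\sum_i\int_{Q''}|\nabla w^i|^p\,dx$ on it. Let $B\subset\subset Q''$ be a ball of radius $\rho$, on whose boundary $w$ has a continuous trace. Fix $i$ and put $c:=\max_{\partial B}w^i+2R\rho$. Then $c\geq v^i-2\ep_n$ in $B$.

Replace $w^i$ by $\min(w^i,c)$ in $B$. This only sets one row of $Dw$ to zero on a subset of $B$, so the new function belongs to $\mathscr A_n$. By minimality, $(w^i-c)^+\in W^{1,p}_0(B)$ has zero gradient. Hence $w^i\leq c$ a.e. in $B$. The same argument from below gives, for the essential oscillation,
\[
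\osc_Bw^i\leq\osc_{\partial B}w^i+4R\rho.
\]
Fix $s\in(N-1,p)$. If $B(x,2r)\subset Q''$, Fubini's theorem and Morrey's inequality on spheres provide $\rho\in(r,2r)$ such that the trace of $w$ on $\partial B(x,\rho)$ is continuous and
\[
\osc_{\partial B(x,\rho)}w\leq Cr\Big(r^{-N}\int_{B(x,2r)}|Dw|^s\,dy\Big)^{1/s}.
\]
Since $|Dw|\leq|Dv_n|$, we deduce that
\begin{equation}\label{osc}
\osc_{B(x,r)}w\leq Cr\,\tilde H_n(x),\qquad\tilde H_n:=1+\big(\mathcal M(1_Q|Dv_n|^s)\big)^{1/s},
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The functions $\tilde H_n$ are lower semicontinuous. They are bounded in $L^p(Q)$ because $p>s$.

Define each component of $\tilde v_n(x)$ as the upper limit, as $r\to0$, of the averages of the corresponding component of $w$ over $B(x,r)$. Then $|\tilde v_n-v|\leq2\sqrt M\ep_n$ everywhere in $Q''$. If $x,y\in\overline{Q'}$ and $4|x-y|<\dist(Q',\partial Q'')$, then \eqref{osc} with $r=2|x-y|$ gives \eqref{onept} with $H_n:=C\tilde H_n$. For the other pairs, \eqref{onept} follows from the uniform bound on $\tilde v_n$, after increasing $C$.
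\end{proof}

\begin{proof}[Proof of Lemma~\ref{face}]
Since $\preceq$ is transitive, we may replace $v_n$ by the functions of Lemma~\ref{regul}. Thus $v_n$ satisfies \eqref{onept}, and $|v_n-v|\leq\delta_n$ on $\overline{Q'}$ for some positive numbers $\delta_n\to0$. Set
\[
\tau(x):=x\cdot e-t,\qquad S:=\overline{Q'}\cap\{\tau=0\},\qquad Q^+:=\overline{Q'}\cap\{\tau\geq0\},
\]
and denote by $x':=x-\tau(x)e$ the projection of $x$ onto $S$. By Fatou's lemma, for a.e. $t$ there are a subsequence and a constant $E$ such that
\[
\int_SH_n^p\,d\mathcal H^{N-1}\leq E.
\]
We fix such a value of $t$.

Let $d:=\min(M,N-1)$. After a rigid motion of the target, $A(S)\subset\RR^d\times\{0\}$. Write $v_n=(b_n,c_n)$ and $v=(b,c)$ according to $\RR^M=\RR^d\times\RR^{M-d}$, the second component being absent if $M=d$. Then $|c|\leq\eta$ on $S$.

\medskip\noindent\emph{First step: A Lipschitz companion of $b_n$.}
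Let $K\geq R+1$ be a large constant, independent of $n$, to be fixed below. The set $G_n:=\{x\in S:H_n(x)\leq K\}$ is closed, and
\begin{equation}\label{cheb}
\mathcal H^{N-1}(S\setminus G_n)\leq EK^{-p}.
\end{equation}
In particular $G_n\neq\emptyset$ if $K$ is large. On $G_n$ the function $b_n-b$ is $2K$-Lipschitz and bounded by $\delta_n$. By Kirszbraun's theorem and a projection onto a ball, it has an extension $g_n:\RR^N\to\RR^d$ with the same two properties. Define
\[
\hat b_n:=b+(1-\tau/\delta_n)^+g_n\quad\mbox{in }Q^+.
\]
This function is $3K$-Lipschitz, and
\[
\hat b_n=b_n\ \mbox{ on }G_n,\qquad\hat b_n=b\ \mbox{ where }\tau\geq\delta_n,\qquad|\hat b_n-b_n|\leq2\delta_n\ \mbox{ in }Q^+.
\]

\medskip\noindent\emph{Second step: The set to be collapsed.}
For $x_0\in S$, put $\rho(x_0):=\min(\delta_n,\dist(x_0,G_n))$. For $x_0\in S\setminus G_n$, define
\[
V_{x_0}:=Q^+\cap B\big(x_0,2\rho(x_0)\big),\qquad B_{x_0}:=B\big(\hat b_n(x_0),9K\rho(x_0)\big)\subset\RR^d.
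\]
We claim that
\begin{equation}\label{inball}
\hat b_n(x)\in B_{x_0}\quad\mbox{and}\quad b_n(x)\in B_{x_0}\qquad\mbox{for all }x\in V_{x_0}.
\end{equation}
Indeed, $|\hat b_n(x)-\hat b_n(x_0)|\leq6K\rho(x_0)$. If $\rho(x_0)=\delta_n$, it follows that $|b_n(x)-\hat b_n(x_0)|\leq8K\rho(x_0)$. Otherwise there is $y\in G_n$ with $|y-x_0|=\rho(x_0)$. Then \eqref{onept} at the point $y$ gives
\[
|b_n(x)-\hat b_n(x_0)|\leq|b_n(x)-b_n(y)|+|\hat b_n(y)-\hat b_n(x_0)|\leq6K\rho(x_0).
\]
This proves \eqref{inball}. Let $U_n$ be the union of the balls $B_{x_0}$, and let $T_n,\ell_n,\gamma_n$ be given by Lemma~\ref{collapse} for $U=U_n$.

Suppose that $d=2$, so that $N=3$ and $p>2$. By Vitali's covering lemma there are pairwise disjoint balls $B(x_j,\rho(x_j))$, with $x_j\in S\setminus G_n$, such that each $x_0\in S\setminus G_n$ satisfies $\rho(x_0)\leq2\rho(x_j)$ and $|x_0-x_j|\leq3\rho(x_j)$ for some $j$. For this $j$ we have $B_{x_0}\subset B(\hat b_n(x_j),27K\rho(x_j))$. The sets $S\cap B(x_j,\rho(x_j))$ are disjoint and do not meet $G_n$. For large $n$, their areas are at least $\frac\pi4\rho(x_j)^2$. Hence, by \eqref{cheb},
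\[
|U_n|\leq CK^2\sum_j\rho(x_j)^2\leq CE\,K^{2-p},
\]
where $C$ is an absolute constant. We now fix $K$ so large that
\begin{equation}\label{disp}
|T_n-{\rm id}|\leq\eta\quad\mbox{for all large }n.
\end{equation}
If $d=1$, then \eqref{disp} holds trivially.

\medskip\noindent\emph{Third step: Truncation in the tent.}
Define in $Q^+$
\[
\ph_n(x):=36K\big(\rho(x')-\tau(x)\big)^+,\qquad
z_n:=\begin{cases}\gamma_n(\hat b_n,b_n,\ph_n),&\mbox{where }\ph_n>0,\\ T_n\circ\hat b_n,&\mbox{where }\ph_n=0.\end{cases}
\]
The function $\ph_n$ is $72K$-Lipschitz. If $\ph_n(x)>0$, then $x\in V_{x'}$, so $z_n(x)$ is well defined by \eqref{inball}. By Lemma~\ref{collapse} (i) and (ii),
\begin{equation}\label{zn}
|z_n-T_n\circ\hat b_n|\leq36K\delta_n\ \mbox{ in }Q^+,\qquad z_n=T_n\circ b\ \mbox{ where }\tau\geq\delta_n.
\end{equation}

The interior of $Q^+$ is covered by the open set $\{\tau(x)>\rho(x')\}$, where $z_n=T_n\circ\hat b_n$, and by countably many sets $V_{x_0}$. The formula $z_n=\gamma_n(\hat b_n,b_n,\ph_n)$ holds throughout $V_{x_0}$, and $\gamma_n$ is Lipschitz on $B_{x_0}\times B_{x_0}\times[0,\infty)$. So $z_n$ is locally of class $W^{1,p}$ in the interior of $Q^+$.

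We split $V_{x_0}$ into two parts. Where $\ph_n\geq\ell_n(\hat b_n,b_n)$, we have $z_n=T_n\circ b_n$. At any other point $x$, Lemma~\ref{collapse} (iii) gives
\[
z_n(x)=\gamma_n\big(\hat b_n(x),y,\ph_n(x)\big)
\]
for every rational point $y\in B_{x_0}$ close enough to $b_n(x)$. For fixed $y$, the right-hand side is a $78K$-Lipschitz function of $x\in V_{x_0}$. There are countably many such $y$, and the gradients of two Sobolev functions agree a.e. on the set where the functions agree. Therefore
\begin{equation}\label{either}
Dz_n=D(T_n\circ b_n)\quad\mbox{or}\quad|Dz_n|\leq78K,\qquad\mbox{a.e. in }Q^+.
\end{equation}
In particular, $z_n$ belongs to $W^{1,p}$ of the interior of $Q^+$.

Next, $z_n-T_n\circ b_n$ tends to zero as $\tau\to0^+$ along every segment normal to $S$. Indeed, if $x'\notin G_n$ and $\tau(x)\leq\rho(x')/2$, then \eqref{inball} gives
\[
\ph_n(x)\geq18K\rho(x')\geq|\hat b_n(x)-b_n(x)|,
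\]
so that $z_n(x)=T_n(b_n(x))$. If $x'\in G_n$, then $\ph_n(x)=0$, and \eqref{onept} at $x'$ gives
\[
|z_n(x)-T_n(b_n(x))|\leq|\hat b_n(x)-b_n(x)|\leq4K\tau(x).
\]
Consequently, $z_n$ and $T_n\circ b_n$ have the same trace on $S$.

\medskip\noindent\emph{Fourth step: Conclusion.}
Define $\theta(y):=(1-2\eta/|y|)^+y$ on $\RR^{M-d}$, with $\theta(0):=0$. This map is $1$-Lipschitz, and $|\theta-{\rm id}|\leq2\eta$. Since $|c|\leq\eta$ on $S$, both $\theta\circ c_n$ and $\theta\circ c$ vanish in $\{|\tau|\leq\delta_n\}$ as soon as $(R+1)\delta_n\leq\eta$. Hence
\[
w_n:=\begin{cases}(T_n\circ b_n,\ \theta\circ c_n),&\mbox{where }\tau<0,\\ (z_n,\ \theta\circ c),&\mbox{where }\tau\geq0,\end{cases}
\]
belongs to $W^{1,p}(Q')^M$ for large $n$. The product map $(T_n,\theta)$ is $1$-Lipschitz on $\RR^M$. So \eqref{three} follows from \eqref{zn} and \eqref{either}, with $L:=78K$.

By \eqref{disp} and Ascoli's theorem, a subsequence of $T_n$ converges locally uniformly to a $1$-Lipschitz map $T$ with $|T-{\rm id}|\leq\eta$. By \eqref{zn}, $w_n$ then converges uniformly to $w:=(T\circ b,\theta\circ c)$. This function is $R$-Lipschitz, and $|w-v|\leq3\eta$.
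\end{proof}

\begin{proof}[Proof of Lemma~\ref{cube}]
By \eqref{coer}, $u_n\rightharpoonup u$ in $W^{1,p}(Q)^M$. Put
\[
\sigma:=\kappa\eta h/4=(4^{2N}+2)\,\eta h,\qquad Q(j):=\{x\in Q:\dist(x,\partial Q)>j\sigma\}.
\]
Then $Q(4)\neq\emptyset$ and $Q^\eta=\overline Q\setminus Q(4)$.

We apply Lemma~\ref{face} once for each of the $2N$ faces of $Q$, taking for $e$ the outer normal. We work on a decreasing family of cubes containing $\overline{Q(1)}$. The output of each application is bounded in $W^{1,p}$ by \eqref{three}, so it can serve as the input of the next one. Each hyperplane is chosen at a distance strictly between $3\sigma$ and $4\sigma$ from the corresponding face, and $\mu$-negligible. The last requirement excludes only countably many positions. The $2N$ hyperplanes bound a box $\Lambda$ with $Q(4)\subset\Lambda\subset\subset Q(3)$.

We end up with a sequence $w_n$ which converges uniformly on $Q(1)$ to a function $w$ with $|w-A|\leq4^{2N}\eta h$. Hence $|w_n-v|\leq\sigma$ for large $n$. Let $\delta_n$ be the largest of the $2N$ thicknesses, and let $L\geq R$ be an integer which exceeds the $2N$ constants. Let $Z_n$ be the set of points of $\overline Q$ at distance at most $\delta_n$ from one of the hyperplanes. Recall that $\preceq$ is transitive and does not increase the norm. So \eqref{three} gives, for large $n$ and a.e. in $Q(1)$:
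\begin{itemize}
\item in $\Lambda\setminus Z_n$, $Dw_n\preceq Du_n$;
\item outside $\Lambda\cup Z_n$, $|Dw_n|\leq R$;
\item in $Z_n\cap Q(3)$, $Dw_n\preceq Du_n$ or $|Dw_n|\leq L$;
\item in $Z_n\setminus Q(3)$, $|Dw_n|\leq L$.
\end{itemize}
For the last item, note that a point outside $Q(3)$ falls in the third case of \eqref{three} at one of the steps.

Let $\chi:Q\to[0,1]$ be $(1/\sigma)$-Lipschitz, with $\chi=1$ in $Q(3)$ and $\chi=0$ outside $Q(2)$. Set $v_n:=v+\chi(w_n-v)$. The cut-off acts only where $Dw_n$ is bounded. Thus, at a.e. point $x\in Q$, one of the following holds: $Dv_n\preceq Du_n$; or $x\in Q^\eta$ and $|Dv_n|\leq R+1$; or $x\in Z_n$ and $|Dv_n|\leq L+1$. In particular $v_n\in v+W^{1,q}_0(Q)^M$, and $|v_n-v|\leq\sigma\leq h$. By \eqref{mono} and \eqref{bound},
\[
\F_n(v_n,Q)\leq\F_n(u_n,Q)+\int_{Q^\eta}a_{n,R+1}\,dx+\int_{Z_n}a_{n,L+1}\,dx.
\]
Since $Q^\eta$ is compact, the upper limit of the first integral is at most $\mu_{R+1}(Q^\eta)$. The second integral tends to zero, because $L$ does not depend on $n$ and the sets $Z_n$ shrink to a compact $\mu$-negligible set.
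\end{proof}

\begin{proof}[Proof of Corollary~\ref{fund}]
For $\ep>0$, let $e_n(\ep)$ be the infimum of $\F_n(w,\om)$ over the functions $w\in v+W^{1,q}_0(\om)^M$ with $|w-v|\leq\ep$. By a diagonal argument it suffices to prove that
\begin{equation}\label{en}
\limsup_{n\to\infty}\big(e_n(\ep)-\F_n(u_n,\om)\big)\leq2N\kappa\eta\,\mu_{R+1}(\om)+\ep
\end{equation}
for all $\ep>0$ and all $\eta>N\|Du-Dv\|_{L^\infty(\om)}$. If $\eta\geq1/(2\kappa)$, take $w=v$. Assume then that $\eta<1/(2\kappa)$.

Choose $h\in(0,\ep)$ small enough for the following two properties to hold. First, the set of points of $\overline\om$ within distance $\sqrt Nh$ of $\partial\om$ has $\mu_R$-measure at most $\ep$. Second, on every cube $Q\subset\om$ of side $h$ and center $x_Q$, both $v$ and $u+(v-u)(x_Q)$ are within $\eta h$ of the affine function tangent to $v$ at $x_Q$.

Consider the translates of the grid of mesh $h$. A given point lies in one of the frames $Q^\eta$ for a proportion at most $2N\kappa\eta$ of the translations. By Fubini's theorem we can choose a translate with $\mu$-negligible hyperplanes, whose cubes $Q\subset\subset\om$ satisfy
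\[
\sum_Q\mu_{R+1}(Q^\eta)\leq2N\kappa\eta\,\mu_{R+1}(\om).
\]
Start from a subsequence which realizes the upper limit in \eqref{en}. Apply Lemma~\ref{cube} to $u_n+(v-u)(x_Q)$, successively in each of these finitely many cubes. Extending the resulting functions by $v$ to the rest of $\om$, we obtain \eqref{en}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{reduc}]
If $\zeta\preceq\xi$, then $\zeta=P\xi$ for some matrix $P$ with $|P|\leq1$. Write $P=P_1\diag(t)P_2$, with $P_1,P_2\in O(M)$ and $t\in[0,1]^M$. The function $t\mapsto F_n(x,\diag(t)P_2\xi)$ is even in each $t_i$ by \eqref{obj}, and convex in each $t_i$ by rank-one convexity. So it is nondecreasing in each $t_i\geq0$, which gives \eqref{mono}.

By \eqref{alt}, only the case $q=\infty$ remains. Consider
\[
F_n^{\rm qc}(x,\xi):=\inf\Big\{\int_YF_n(x,\xi+D\ph(y))\,dy:\ \ph\in W^{1,\infty}_0(Y)^M\Big\}.
\]
By Dacorogna's formula \cite[Theorem~6.9]{Dac}, $F_n^{\rm qc}(x,\cdot)$ is the quasiconvex envelope of $F_n(x,\cdot)$. Being finite, it is rank-one convex and continuous. The infimum may be restricted to a sequence $\{\ph_j\}$ which is dense in $C^1_c(Y)^M$ for the $C^1$ norm. Hence $F_n^{\rm qc}$ is a Carath\'eodory function. It inherits \eqref{coer}, \eqref{obj} and \eqref{bound}, so it satisfies \eqref{mono}.

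Fix $n$, an open set $\om\subset\Om$, a function $w\in W^{1,\infty}(\om)^M$, and $\ep>0$. The functions
\[
f_j(x):=\int_YF_n(x,Dw(x)+D\ph_j(y))\,dy
\]
are integrable by \eqref{bound}, and their infimum is $F_n^{\rm qc}(x,Dw)$. Approximate this infimum by the minimum of finitely many $f_j$, and approximate the sets where each of them is minimal by finite unions of cubes. We find disjoint cubes $Q_i=x_i+h_iY\subset\om$ and indices $j_i$, finite in number, such that
\[
\sum_i\int_{Q_i}f_{j_i}\,dx+\int_{\om\setminus\bigcup_iQ_i}F_n(x,Dw)\,dx<\int_\om F_n^{\rm qc}(x,Dw)\,dx+\ep.
\]
Extend $\ph_{j_i}$ periodically, and add $\frac{h_i}l\ph_{j_i}(l(x-x_i)/h_i)$ to $w$ in $Q_i$. As the integer $l$ tends to infinity, the energy in $Q_i$ tends to $\int_{Q_i}f_{j_i}\,dx$, by the Riemann--Lebesgue lemma for functions of $L^1(Q_i;C_{\rm per}(Y))$. Hence there is $\tilde w\in w+W^{1,\infty}_0(\om)^M$ such that
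\[
|\tilde w-w|\leq\ep,\qquad\F_n(\tilde w,\om)\leq\int_\om F_n^{\rm qc}(x,Dw)\,dx+\ep.
\]
Together with $F_n^{\rm qc}\leq F_n$, this shows that the infima \eqref{mn} are the same for both densities, and that all the conclusions of Theorem~\ref{thm1} pass from $F_n^{\rm qc}$ to $F_n$.
\end{proof}

\end{document}
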